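\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate,fullpage}
\usepackage{hyperref}
\usepackage[utf8]{inputenc}

\providecommand{\EE}{\mathbb{E}}
\newcommand{\Rq}{\mathsf{R}}
\newcommand{\Qq}{\mathsf{Q}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Quantum speedups are at most quadratic for symmetric functions, and polynomial for symmetric promises}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
 We prove that if a partial function over any finite alphabet is invariant under permuting the input positions, then its randomized query complexity is at most quadratic in its quantum query complexity. This is optimal, and confirms a conjecture of Aaronson and Ambainis.
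 If only the domain of the function is invariant, we prove the same statement with a sixth power in place of the square. This settles a problem left open by Ben-David.
\end{abstract}

\section{Introduction} \label{sec:intro}

Aaronson and Ambainis~\cite{AA} proved that sufficiently symmetric problems admit no superpolynomial quantum speedup. Let $\Sigma$ be a finite alphabet, let $X \subseteq \Sigma^n$ (the \emph{promise}), and write $\Rq(f)$ and $\Qq(f)$ for the randomized and quantum query complexities of $f\colon X \to \{0,1\}$. They showed that $\Rq(f) = \tilde O(\Qq(f)^7)$ whenever $f$ is invariant both under permuting the positions and under renaming the symbols. They conjectured that the exponent can be lowered to~$2$, which would match Grover search.\footnote{This is different from the conjecture on influential variables made in the same paper, for which see Turturean~\cite{Turturean}.}

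We prove their conjecture, using only the first kind of invariance. Call the promise $X$ \emph{symmetric} if it is closed under permuting the positions, and call $f$ \emph{symmetric} if in addition such permutations preserve its value.

\begin{theorem} \label{thm:function}
 Every symmetric function $f\colon X \to \{0,1\}$ satisfies $\Rq(f) = O(\Qq(f)^2)$.
\end{theorem}
(Implied constants are universal, and in particular do not depend on $n$ or $\Sigma$. The query model is recalled in Section~\ref{sec:prel}.)

The case $|\Sigma| = 2$ appears in~\cite{AA}. For general alphabets, the best previous bound that we know of is $\Rq(f) = O(\Qq(f)^3)$, due to Chailloux~\cite{Chailloux}. Building on Zhandry~\cite{ZhandrySmall}, he replaces a random permutation of the positions by a random map taking only $m$ values. The two can be told apart by finding a collision, which takes about $m^{1/3}$ quantum queries, so that replacement cannot give an exponent below~$3$.

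Ben-David~\cite{BenDavid} asked what happens when the promise is symmetric but the function is arbitrary. This setting contains all symmetric functions, and also all total functions, for which a polynomial bound is due to Beals et al.~\cite{Beals}. He proved a polynomial bound when $X$ is a single orbit (such as a slice of the hypercube), and when the alphabet has constant size. The case of large alphabets was left open. We settle it, with an exponent smaller than those obtained in~\cite{BenDavid} for the special cases.

\begin{theorem} \label{thm:promise}
 If $X$ is symmetric, then every $f\colon X \to \{0,1\}$ satisfies $\Rq(f) = O(\Qq(f)^6)$.
\end{theorem}

Both theorems are the case $k=1$ of a result about \emph{arrays} $x\colon [n]^k \to \Sigma$. A permutation $\pi$ of $[n] = \{1,\ldots,n\}$ turns $x$ into the array $x^\pi(u_1,\ldots,u_k) = x(\pi(u_1),\ldots,\pi(u_k))$, and symmetry now refers to these operations.

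\begin{theorem} \label{thm:main}
 For some universal constant $c$, every function $f\colon X \to \{0,1\}$ on a symmetric promise $X \subseteq \Sigma^{[n]^k}$ satisfies $\Rq(f) \leq (ck\Qq(f))^{6k}$. If $f$ itself is symmetric, then $\Rq(f) \leq (ck\Qq(f))^{2k}$.
\end{theorem}

For properties of $k$-uniform hypergraphs with $k$ fixed, the second bound improves on the bound $O(\Qq(f)^{3k})$ of Ben-David et al.~\cite{BCGKPW}. The first bound applies, for example, to every function of a labeled graph which is given by its adjacency matrix and is promised to be planar.

One step of our proof resembles an argument of Filmus and Ihringer~\cite{FI}, who proved that Boolean functions of constant degree on the slice are juntas. Their key idea is to fix each coordinate in turn, describe every restriction by a junta, and then show that all these descriptions come from a single global one. A similar pattern appears here. The state of a quantum algorithm running on $x^\pi$ is a low degree function of~$\pi$. A query to position $i$ is easy to analyze once $\pi(i)$ is fixed, but the algorithm queries all positions in superposition. We therefore need one decomposition into juntas which serves all the restrictions at once, and Lemma~\ref{lem:restrictions} provides it.

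Two lines of work enter the proof. We store the juntas in a \emph{compressed oracle}, a device introduced by Zhandry~\cite{ZhandryCompressed} and adapted to permutations by Rosmanis~\cite{Rosmanis}, Unruh~\cite{Unruh} and Carolan~\cite{Carolan}. We then shrink the range of this oracle to a random set of quadratic size. This step is inspired by the simulation of an oracle using copies of a quantum state~\cite{JLS,WangZhang,TWZ}. Those works concern oracles which reflect about, encode or prepare a state, rather than oracles which reveal the entries of a string.

\section{Preliminaries} \label{sec:prel}

All Hilbert spaces are complex and finite-dimensional. An operator on one factor of a tensor product is understood to act as the identity on the others.

\paragraph{Query complexity.} Identify $\Sigma$ with a cyclic group. A classical query reads one entry of the array $x$. A quantum query is the unitary $\ket{u,a} \mapsto \ket{u,a+x(u)}$, where $u \in [n]^k$ and $a \in \Sigma$. A quantum algorithm alternates queries with unitaries that do not depend on $x$, and ends with a measurement. The quantities $\Rq(f)$ and $\Qq(f)$ are the least numbers of queries needed to output $f(x)$ with probability at least $2/3$ for every $x \in X$. Computation between queries is free.

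\paragraph{Runs.} A \emph{run} with $q$ queries takes place in a space $\mathbb{C}^n \otimes \mathcal{W}$, whose first factor is the \emph{index register}. It starts at a unit vector. Step $\tau \in [q]$ applies a \emph{query} $\sum_{i} \proj{i} \otimes O_{\tau,i}$, where each $O_{\tau,i}$ is unitary, and then a unitary $U_\tau$. The \emph{acceptance probability} is $\|\Pi\varphi\|^2$, where $\varphi$ is the final state and $\Pi$ is an orthogonal projection. Let $w_\tau$ be the distribution of the index register if it were measured just before step~$\tau$. The \emph{query distribution} of the run is $w = (w_1+\cdots+w_q)/q$. We will need the hybrid argument of Bennett et al.~\cite{BBBV}.

\begin{lemma} \label{lem:hybrid}
 Consider two runs which differ only in the operators $O_{\tau,i}$ with $i \in B$. If their acceptance probabilities differ by at least $1/4$, then the query distribution of the first run satisfies $w(B) \geq 1/(256q^2)$.
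\end{lemma}
\begin{proof}
 Step $\tau$ increases the distance between the two states by at most $2\sqrt{w_\tau(B)}$. By Cauchy--Schwarz, the final distance is at most $2q\sqrt{w(B)}$. Hence $1/4 \leq 4q\sqrt{w(B)}$.
\end{proof}

A \emph{permutation algorithm} consists of an initial state, unitaries $U_\tau$ and a projection $\Pi$ as above, together with unitaries $W_{\tau,v}$ on $\mathcal{W}$ for $\tau \in [q]$ and $v \in [n]$. Its run on a permutation $\pi$ of $[n]$ is given by $O_{\tau,i} = W_{\tau,\pi(i)}$.

\paragraph{Compressed oracles.} The \emph{memory} $\mathcal{D}$ is the Hilbert space with orthonormal basis $\ket{\alpha}$, where $\alpha$ ranges over the injective partial maps from $[n]$ to $[n]$. Write $|\alpha| = |\dom\alpha|$. Given $A \subseteq [n]$, $i \in [n]$, and $\alpha$ with $i \notin \dom\alpha$ and $\im\alpha \subsetneq A$, put
\[
 \ket{\alpha +_A i} = \frac{1}{\sqrt{|A| - |\alpha|}} \sum_{v \in A \setminus \im\alpha} \ket{\alpha[i \mapsto v]},
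\]
where $\alpha[i\mapsto v]$ extends $\alpha$ by sending $i$ to $v$. For fixed $A$ and $i$, the vectors $\ket{\alpha}$ and $\ket{\alpha +_A i}$, taken over all such $\alpha$, are orthonormal. Let $F_i^A$ be the unitary involution which exchanges each $\ket{\alpha}$ with $\ket{\alpha +_A i}$, and fixes everything orthogonal to these vectors.

Consider a permutation algorithm, and let $\widehat W_{\tau,i}$ be the unitary on $\mathcal{W} \otimes \mathcal{D}$ which, when the memory holds $\alpha$, applies $W_{\tau,\alpha(i)}$ if $i \in \dom\alpha$, and does nothing otherwise. For disjoint $S,A \subseteq [n]$, the \emph{$(S,A)$-run} of the algorithm takes place in $\mathbb{C}^n \otimes \mathcal{W} \otimes \mathcal{D}$. The memory starts at the empty map, and the queries are given by
\begin{equation} \label{eq:compressed}
 O_{\tau,i} = \begin{cases} W_{\tau,i} & \text{if } i \in S, \\ F_i^A \, \widehat W_{\tau,i} \, F_i^A & \text{if } i \notin S. \end{cases}
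\end{equation}
The rest of the algorithm is unchanged. During the first $\tau$ steps, the memory is supported on maps with $|\alpha| \leq \tau$ and $\im\alpha \subseteq A$. Informally, this run imitates a permutation which fixes $S$ pointwise and sends everything else into $A$, even when $A$ is much too small for such a permutation to exist.

\paragraph{The symmetric group.} Let $\Omega$ be a set of size $N$. The irreducible representations of $\Sym(\Omega)$ are indexed by the partitions $\lambda$ of $N$. We use two standard facts about them, both of which can be found in~\cite{Sagan}. The \emph{hook length formula} states that the dimension $d_\lambda$ is $N!$ divided by the product of the hook lengths of $\lambda$. The \emph{branching rule} states that the restriction of $\lambda$ to a point stabilizer is the direct sum of the partitions obtained from $\lambda$ by removing one box.

The \emph{level} of $\lambda$ is $N - \lambda_1$. In a unitary representation of $\Sym(\Omega)$, we write $\psi^{=t}$ for the projection of a vector $\psi$ to the isotypic components of level~$t$. We say that $\psi$ has \emph{level~$t$} if $\psi = \psi^{=t}$, and \emph{degree at most $q$} if $\psi^{=t} = 0$ for all $t>q$.

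For $I \subseteq \Omega$, let $E_I$ be the operator which averages over $\Sym(\Omega \setminus I)$. It is an orthogonal projection, it preserves levels, and $E_I E_J = E_I$ whenever $I \subseteq J$. By the branching rule, its rank on the irreducible representation $\lambda$ is the number of ways to reduce $\lambda$ to a single row by removing $|I|$ boxes one at a time. In particular,
\begin{equation} \label{eq:vanish}
 E_I \psi^{=t} = 0 \quad \text{whenever } |I| < t.
\end{equation}

Our main example is $L^2(\Sym(\Omega))$, with the uniform probability measure and the action $(\sigma\psi)(\pi) = \psi(\pi\circ\sigma)$. Here $E_I$ is the projection onto the \emph{$I$-juntas}, which are the functions depending only on $\pi|_I$. By~\eqref{eq:vanish}, an $I$-junta has degree at most $|I|$.

\section{Main theorem} \label{sec:main}

Throughout this section, $X \subseteq \Sigma^{[n]^k}$ is a symmetric promise and $f\colon X \to \{0,1\}$ is non-constant (constant functions need no queries). Taking a majority vote, we obtain a quantum algorithm for $f$ with error at most $1/100$ which makes $T = O(\Qq(f))$ queries. Put
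\[
 q = 2kT, \qquad b = 256q^2.
\]

For each $x \in X$ we construct a permutation algorithm $P_x$ with $q$ queries, whose run on $\pi$ imitates the quantum algorithm on $x^\pi$. A query to the entry $(u_1,\ldots,u_k)$ is replaced by the following procedure. Take $k$ new registers with basis $\ket{0},\ldots,\ket{n}$, each initially $\ket{0}$. For $j = 1,\ldots,k$, swap $u_j$ into the index register, make a query in which $W_{\tau,v}$ exchanges $\ket{0}$ and $\ket{v}$ in the $j$th new register, and swap $u_j$ back. Next, if the new registers hold $v_1,\ldots,v_k$ and none of these is $0$, add $x(v_1,\ldots,v_k)$ to the answer register. Finally, repeat the $k$ queries, which in the run on $\pi$ resets the new registers.

Let $p_x(\pi)$ and $p_x(S,A)$ be the acceptance probabilities of the run of $P_x$ on $\pi$ and of its $(S,A)$-run. We record two properties.
\begin{enumerate}[(P1)]
 \item $|p_x(\pi) - f(x^\pi)| \leq 1/100$ for every $\pi$. This holds since $x^\pi \in X$.
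 \item All states of the $(S,A)$-run are determined by the entries of $x$ in $(S \cup A)^k$. Indeed, at the moment that $x$ is consulted, each of the $k$ new registers has taken part in only one query, and so it holds either $0$ or an element of $S \cup A$.
\end{enumerate}

The proof of Theorem~\ref{thm:main} has three parts.
\begin{enumerate}
 \item Bootstrapping: The value $f(x)$ is preserved by all permutations which fix a certain set of $O(q^4)$ points. Also, a low degree function of a permutation can be encoded, almost isometrically, as a list of juntas.
 \item Induction: The same list describes all restrictions obtained by fixing one coordinate. Induction on the queries then shows that a random permutation can be replaced by an $(S,A)$-run, where $A$ is a random set of size $O(q^2)$.
 \item Culmination: A classical algorithm computes a symmetric function by simulating one such run, and an arbitrary function by simulating $O(q^4)$ of them.
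\end{enumerate}

\subsection{Bootstrapping} \label{sec:bootstrap}

On the slice, the coordinates of a junta can be collected from a maximal family of disjoint influential transpositions~\cite{FI}. Here we use a maximal family of disjoint permutations. The argument is Nisan's bound on certificate complexity~\cite{Nisan}, which was adapted to permutations in~\cite{BenDavid,DFLLV}.

\begin{lemma} \label{lem:certificate}
 For every $x \in X$ there is a set $C \subseteq [n]$ of size at most $3b^2$ such that $f(x^\pi) = f(x)$ for all permutations $\pi$ fixing $C$ pointwise.
\end{lemma}
\begin{proof}
 Write $g(\pi) = f(x^\pi)$. Call a set $B$ \emph{sensitive at $\sigma$} if some permutation $\sigma'$ agrees with $\sigma$ outside $B$ and has $g(\sigma') \neq g(\sigma)$. By (P1) and Lemma~\ref{lem:hybrid}, such a set has mass at least $1/b$ under the query distribution of $P_x$ on $\sigma$. Thus at most $b$ pairwise disjoint sets are sensitive at $\sigma$.

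 Choose permutations $\sigma_1,\sigma_2,\ldots$ for as long as possible, where $\sigma_j$ has the smallest support among the permutations $\sigma$ with $g(\sigma) \neq g(\mathrm{id})$ whose support avoids those of $\sigma_1,\ldots,\sigma_{j-1}$. The supports are disjoint and sensitive at the identity, so at most $b$ permutations are chosen. Let $C$ be the union of their supports. Since the process has stopped, $g(\pi) = g(\mathrm{id})$ whenever $\pi$ fixes $C$ pointwise.

 We finish by showing that each $\sigma = \sigma_j$ moves at most $3b$ points. If $\sigma(i) \neq i$, then $\sigma' = \sigma \circ (i\;\,\sigma(i))$ fixes $\sigma(i)$, and its support is properly contained in that of $\sigma$. By minimality $g(\sigma') = g(\mathrm{id})$, so the pair $\{i,\sigma(i)\}$ is sensitive at $\sigma$. A cycle of length $\ell \geq 2$ contains $\lfloor \ell/2 \rfloor \geq \ell/3$ disjoint pairs of this form, and there are at most $b$ such pairs altogether.
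\end{proof}

We turn to decomposing a function into juntas. On a product space, the squared norms of the juntas at a given level add up exactly to the squared norm of that level. On the symmetric group there is a small excess, which we need to know to within $1/N$.

\begin{lemma} \label{lem:frame}
 Let $\psi$ be a vector of level $t$ in a unitary representation of $\Sym(\Omega)$, where $N = |\Omega| \geq \max(1,16t^2)$. Then
\[
 \left(1 + \frac{t}{N}\right) \|\psi\|^2 \leq \sum_{|I| = t} \|E_I \psi\|^2 \leq \left(1 + \frac{t+1}{N}\right) \|\psi\|^2.
\]
\end{lemma}
\begin{proof}
 The case $t=0$ is trivial, so let $t \geq 1$. The sum equals $\langle \psi, Z\psi \rangle$, where $Z = \sum_{|I|=t} E_I$. Since $Z$ is a central element of the group algebra, it acts on each irreducible representation $\lambda$ as a scalar $z_\lambda$. It suffices to bound $z_\lambda$ for $\lambda = (N-t,\mu)$, where $\mu$ is a partition of $t$.

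 Each $E_I$ has rank $d_\mu$ on $\lambda$, so taking traces gives $z_\lambda = \binom{N}{t} d_\mu/d_\lambda$. Let $\mu'_j$ be the length of the $j$th column of $\mu$, so that $\mu'_1 + \cdots + \mu'_t = t$. The $j$th hook length in the first row of $\lambda$ is $N-t-j+1+\mu'_j$, and the other hook lengths are those of $\mu$. Therefore
\[
 z_\lambda = \prod_{j=1}^{t} \left(1 + \frac{\mu'_j}{N-t-j+1}\right).
\]
 This shows that $1 + t/N \leq z_\lambda \leq e^u$, where $u = t/(N-2t)$. From $N \geq 16t^2$ we get $N - 2t \geq 7N/8$, and hence $u - t/N \leq 1/(7N)$ and $u^2 \leq 4/(49N)$. Consequently $e^u \leq 1+u+u^2 \leq 1 + (t+1)/N$.
\end{proof}

Until the end of Section~\ref{sec:induction}, fix $x \in X$ and $S \subseteq [n]$, put $\Omega = [n] \setminus S$ and $G = \Sym(\Omega)$, and assume that $N = |\Omega| \geq 20q^2$. We regard elements of $G$ as permutations of $[n]$ which fix $S$ pointwise.

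An $I$-junta $h \in L^2(G)$ can be viewed as a function of an injection $\alpha\colon I \to \Omega$. We store it in the memory as the vector
\[
 [h]_I = \sqrt{\frac{(N-|I|)!}{N!}} \sum_{\alpha\colon I \hookrightarrow \Omega} h(\alpha) \ket{\alpha}.
\]
This vector has norm $\|h\|$, and vectors with different subscripts are orthogonal. For $\psi \in L^2(G)$, define its \emph{list of juntas} by
\[
 K\psi = \sum_{I \subseteq \Omega} \bigl[E_I \psi^{=|I|}\bigr]_I.
\]

\begin{corollary} \label{cor:isometry}
 If $\psi$ has degree at most $q$ then $\|\psi\| \leq \|K\psi\| \leq (1+q/N)\|\psi\|$.
\end{corollary}
\begin{proof}
 We have $\|K\psi\|^2 = \sum_{t \leq q} \sum_{|I|=t} \|E_I\psi^{=t}\|^2$. Now apply Lemma~\ref{lem:frame} to each level, and use $1+(q+1)/N \leq (1+q/N)^2$.
\end{proof}

\subsection{Induction} \label{sec:induction}

Fix $i \in \Omega$, and let $H = \Sym(\Omega \setminus \{i\})$. The action of $H$ on $L^2(G)$ treats each of the restrictions $\pi(i) = v$ separately. It has its own notion of level, and we write $\psi^{=t,i}$ for the part of $\psi$ of $H$-level $t$. For $I \subseteq \Omega \setminus \{i\}$, the averaging operator of $H$ associated with $I$ is $E_{I+i}$, where $I+i = I \cup \{i\}$. Thus the lists of juntas of all these restrictions, together with the value $\pi(i)$, are recorded by
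\[
 K_i \psi = \sum_{I \subseteq \Omega \setminus \{i\}} \bigl[E_{I+i}\, \psi^{=|I|,i}\bigr]_{I+i}.
\]
The next lemma says that for every $i$, this record can be read off from the single list $K\psi$. It is important that the error does not grow with the degree. We abbreviate $F_i = F_i^\Omega$.

\begin{lemma} \label{lem:restrictions}
 If $\psi$ has degree at most $q$ then $\|F_i K\psi - K_i\psi\|^2 \leq \frac{2}{N} \|\psi\|^2$.
\end{lemma}
\begin{proof}
 In this proof, $I$ denotes a subset of $\Omega \setminus \{i\}$, and $J$ an arbitrary subset of $\Omega$. By the definition of $F_i$, every $I$-junta $h$ satisfies $F_i[h]_I = [h]_{I+i}$, and every $(I+i)$-junta $h$ with $E_I h = 0$ satisfies $F_i[h]_{I+i} = [h]_{I+i}$. The second statement applies to $h = E_{I+i}\psi^{=|I|+1}$, by~\eqref{eq:vanish}. Hence $F_iK\psi - K_i\psi = \sum_I [\Delta_I]_{I+i}$, where for $|I| = t$,
\[
 \Delta_I = E_I \psi^{=t} + E_{I+i}\psi^{=t+1} - E_{I+i}\psi^{=t,i}.
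\]

 By the branching rule, there is an orthogonal decomposition $\psi^{=t} = \xi_t + \eta_t$ into two vectors of $G$-level $t$, where $\xi_t$ has $H$-level $t$ and $\eta_t$ has $H$-level $t-1$ (with $\eta_0 = 0$). Both vectors vanish for $t > q$. In this notation $\psi^{=t,i} = \xi_t + \eta_{t+1}$. Applying~\eqref{eq:vanish} to $H$ gives $E_{I+i}\xi_{t+1} = 0$, and so
\[
 \Delta_I = E_I \eta_t - (E_{I+i} - E_I)\xi_t.
\]
 The projections $E_I$ and $E_{I+i} - E_I$ have orthogonal ranges. Therefore
\begin{equation} \label{eq:delta}
 \|\Delta_I\|^2 = \|E_I\eta_t\|^2 + \bigl(\|E_{I+i}\xi_t\|^2 - \|E_I\xi_t\|^2\bigr).
\end{equation}

 We sum~\eqref{eq:delta} over all $I$ of size $t \leq q$. Since $N - 1 \geq 16q^2$, Lemma~\ref{lem:frame} applies to both $G$ and $H$. For $t \geq 1$, the first term contributes
\begin{align*}
 \sum_{|I|=t} \|E_I\eta_t\|^2 &= \sum_{|J|=t} \|E_J\eta_t\|^2 - \sum_{|I|=t-1} \|E_{I+i}\eta_t\|^2 \\
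 &\leq \left(\frac{t+1}{N} - \frac{t-1}{N-1}\right) \|\eta_t\|^2 \leq \frac{2}{N}\|\eta_t\|^2.
\end{align*}
 If $|J| = t$ and $i \in J$ then $E_J\xi_t = 0$, again by~\eqref{eq:vanish} for $H$. So the second term contributes
\[
 \sum_{|I|=t} \|E_{I+i}\xi_t\|^2 - \sum_{|J|=t} \|E_J\xi_t\|^2 \leq \left(\frac{t+1}{N-1} - \frac{t}{N}\right)\|\xi_t\|^2 \leq \frac{2}{N}\|\xi_t\|^2,
\]
 where the last inequality uses $t+2 \leq N$. The lemma follows by summing over $t$.
\end{proof}

Corollary~\ref{cor:isometry} and Lemma~\ref{lem:restrictions} extend to functions with values in a Hilbert space, by applying them to each coordinate. This lets us follow the algorithm one query at a time. The result is a soundness bound for the compressed oracle without inverse queries; see~\cite{Rosmanis,Carolan} for earlier analyses of such oracles, the former also by representation theory.

\begin{lemma} \label{lem:induction}
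 We have $|p_x(S,\Omega) - \EE_{\pi \in G}[p_x(\pi)]| \leq 8q/\sqrt{N}$.
\end{lemma}
\begin{proof}
 Let $\psi_\tau(\pi)$ be the state after $\tau$ steps of the run of $P_x$ on $\pi \in G$, and let $\varphi_\tau$ be the state after $\tau$ steps of the $(S,\Omega)$-run. Expanding each query as a sum over the index shows that $\psi_\tau$ is a sum of juntas on at most $\tau$ coordinates, so it has degree at most $\tau$. We prove by induction that
\begin{equation} \label{eq:induction}
 \|\varphi_\tau - K\psi_\tau\| \leq 3\tau/\sqrt{N}.
\end{equation}
 This holds for $\tau = 0$, since $K$ maps the constant function $1$ to the empty map.

 For the inductive step, write $\psi_{\tau-1} = \sum_i \ket{i} \otimes \chi_i$. The query replaces $\chi_i$ by the function $\chi'_i(\pi) = W_{\tau,\pi(i)}\chi_i(\pi)$, and both functions have degree at most $q$. Let $O_{\tau,i}$ be as in~\eqref{eq:compressed}, with $A = \Omega$. If $i \in S$ then $O_{\tau,i}K\chi_i = K\chi'_i$.

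 Suppose that $i \in \Omega$. Multiplication by a function of $\pi(i)$ commutes with the action of $\Sym(\Omega \setminus \{i\})$, hence with its level projections and with the operators $E_{I+i}$. This gives the exact identity $K_i\chi'_i = \widehat W_{\tau,i}K_i\chi_i$. As $F_i$ is a unitary involution, two applications of Lemma~\ref{lem:restrictions} yield
\begin{align*}
 \|O_{\tau,i}K\chi_i - K\chi'_i\| &= \|\widehat W_{\tau,i}F_iK\chi_i - F_iK\chi'_i\| \\
 &\leq \|F_iK\chi_i - K_i\chi_i\| + \|K_i\chi'_i - F_iK\chi'_i\| \leq \frac{3}{\sqrt{N}}\|\chi_i\|.
\end{align*}
 The errors for different values of the index register are orthogonal, and $\sum_i \|\chi_i\|^2 = 1$. So the query adds at most $3/\sqrt{N}$ to the distance. The unitary $U_\tau$ commutes with $K$ and adds nothing. This proves~\eqref{eq:induction}.

 The projection $\Pi$ also commutes with $K$. By~\eqref{eq:induction} and Corollary~\ref{cor:isometry}, the numbers $\|\Pi\varphi_q\|$ and $\|\Pi\psi_q\|$ differ by at most $3q/\sqrt{N} + q/N \leq 4q/\sqrt{N}$. Both lie in $[0,1]$, and their squares are the two quantities in the statement.
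\end{proof}

A second induction on the queries replaces the range $\Omega$ by a small random subset.

\begin{lemma} \label{lem:subsample}
 Let $20q^2 \leq m \leq N$, and let $A$ be a uniformly random subset of $\Omega$ of size $m$. Then $|\EE_A[p_x(S,A)] - p_x(S,\Omega)| \leq 8q/\sqrt{m}$.
\end{lemma}
\begin{proof}
 Introduce a register with an orthonormal basis $\ket{A}$ indexed by the $m$-subsets of $\Omega$, and let $\widetilde F_i = \sum_A F_i^A \otimes \proj{A}$. On the span of the maps $\alpha$ with $\im\alpha \subseteq \Omega$ and $|\alpha| \leq m$, define an isometry
\[
 V\ket{\alpha} = \binom{N-|\alpha|}{m-|\alpha|}^{-1/2} \sum_{A \supseteq \im\alpha} \ket{\alpha}\ket{A}.
\]
 We claim that for every $i \in \Omega$, and every vector $\varphi$ in this span which is supported on maps of size at most $q$,
\begin{equation} \label{eq:intertwine}
 \|\widetilde F_i V\varphi - VF_i\varphi\| \leq \frac{2}{\sqrt{m}}\|\varphi\|.
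\end{equation}

 Consider a map $\beta$ with $i \notin \dom\beta$, $\im\beta \subseteq \Omega$ and $|\beta| \leq q$. Let $\mathcal{D}_\beta$ be the span of $\ket{\beta}$ and of the vectors $\ket{\beta[i \mapsto v]}$ for $v \in \Omega \setminus \im\beta$. These spaces are mutually orthogonal, and both $\widetilde F_iV$ and $VF_i$ keep the memory inside $\mathcal{D}_\beta$. It is therefore enough to prove~\eqref{eq:intertwine} for all $\varphi \in \mathcal{D}_\beta$.

 Put $N' = N - |\beta|$, $m' = m - |\beta|$ and $B_j = \binom{N'-j}{m'-j}$. Since $N'B_1 = m'B_0$, we have
\[
 V\ket{\beta} = B_0^{-1/2}\sum_{A \supseteq \im\beta} \ket{\beta}\ket{A}, \qquad
 V\ket{\beta +_\Omega i} = B_0^{-1/2}\sum_{A \supseteq \im\beta} \ket{\beta +_A i}\ket{A}.
\]
 Thus $\widetilde F_iV$ and $VF_i$ agree on $\ket{\beta}$ and on $\ket{\beta +_\Omega i}$, and we may assume that $\varphi$ is orthogonal to both. In other words, $\varphi = \sum_v c_v \ket{\beta[i \mapsto v]}$ with $\sum_v c_v = 0$, and $F_i\varphi = \varphi$.

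 For each $A \supseteq \im\beta$, the vector $V\varphi$ is orthogonal to $\ket{\beta}\ket{A}$, and its coefficient along $\ket{\beta +_A i}\ket{A}$ is $\gamma_A = (m'B_1)^{-1/2}\sum_{v \in A \setminus \im\beta} c_v$. Hence
\begin{align*}
 \|\widetilde F_iV\varphi - V\varphi\|^2 = 2\sum_A |\gamma_A|^2
 &= \frac{2}{m'B_1}\Bigl(B_1\sum_v |c_v|^2 + B_2\sum_{v \neq v'} c_v\overline{c_{v'}}\Bigr) \\
 &= \frac{2(B_1 - B_2)}{m'B_1}\|\varphi\|^2 \leq \frac{2}{m'}\|\varphi\|^2.
\end{align*}
 Since $m' \geq m/2$, this proves~\eqref{eq:intertwine}.

 Now perform all the $(S,A)$-runs in uniform superposition over $A$, that is, use $\widetilde F_i$ in place of $F_i^A$. This process accepts with probability $\EE_A[p_x(S,A)]$. Its initial state is $V\varphi_0$, where $\varphi_\tau$ again denotes the state of the $(S,\Omega)$-run. The isometry $V$ commutes with $W_{\tau,i}$, $\widehat W_{\tau,i}$, $U_\tau$ and $\Pi$. For each value of the index register, a query uses $F_i$ at most twice, and in the $(S,\Omega)$-run it does so on states supported on maps of size at most~$q$. By~\eqref{eq:intertwine} and induction, the state of the new process after $\tau$ steps is within $4\tau/\sqrt{m}$ of $V\varphi_\tau$. The acceptance probabilities therefore differ by at most $8q/\sqrt{m}$.
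\end{proof}

\begin{corollary} \label{cor:simulation}
 Let $m = (1600q)^2$, let $x \in X$, and let $S \subseteq [n]$ satisfy $n - |S| \geq m$. If $A$ is a uniformly random $m$-subset of $[n] \setminus S$, and $\pi$ is a uniformly random permutation fixing $S$ pointwise, then
\[
 \bigl|\EE_A[p_x(S,A)] - \EE_\pi[f(x^\pi)]\bigr| \leq \frac{2}{100}.
\]
\end{corollary}
\begin{proof}
 Lemmas~\ref{lem:induction} and~\ref{lem:subsample} together contribute an error of at most $16q/\sqrt{m} = 1/100$, and (P1) contributes at most $1/100$ more.
\end{proof}

\subsection{Culmination} \label{sec:culmination}

We keep the value $m = (1600q)^2$. For a symmetric function, one sample is all that we need.

\begin{lemma} \label{lem:function}
 If $f$ is symmetric then $\Rq(f) \leq m^k$.
\end{lemma}
\begin{proof}
 If $n < m$, read the whole input. Otherwise choose a uniformly random $m$-subset $A \subseteq [n]$, and read the entries of $x$ in $A^k$. By (P2) we can compute $p_x(\emptyset,A)$, and we output $1$ with this probability. Since $f(x^\pi) = f(x)$ for all $\pi$, Corollary~\ref{cor:simulation} bounds the error by $2/100$.
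\end{proof}

For an arbitrary function, the same algorithm would work with $S = C$, if we knew the set $C$ of Lemma~\ref{lem:certificate}. We do not know it, and we cannot even afford to identify the orbit of $x$. However, the $(S,A)$-run and the $(S \cup C,A)$-run differ only on the indices in $C \setminus S$. If the first gives the wrong answer and the second gives the right one, then the query distribution of the first points to a new element of $C$. Bounding the number of such failures by the size of a certificate is in the spirit of the simulations for total functions~\cite{Nisan,Beals}.

\begin{lemma} \label{lem:promise}
 Let $L = 30b^2$ and $M = L(m+b)$. Then $\Rq(f) \leq (11M)^k$.
\end{lemma}
\begin{proof}
 If $n < 11M$, read the whole input. Otherwise start with $S = \emptyset$, and perform $L$ rounds of the following form.
 \begin{enumerate}[(a)]
  \item Choose a uniformly random $m$-subset $A \subseteq [n] \setminus S$, and read the entries of $x$ in $(S \cup A)^k$ which are not yet known.
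  \item Using (P2), compute the acceptance probability $p_x(S,A)$ and the query distribution $w$ of the $(S,A)$-run. The \emph{vote} of the round is $1$ if $p_x(S,A) \geq 1/2$, and $0$ otherwise.
  \item Draw $b$ independent samples from $w$. Add them, and the elements of $A$, to $S$.
 \end{enumerate}
 Output the vote of a uniformly random round. The final set $S$ has size at most $M$, and all entries that were read lie in $S^k$. So the algorithm makes at most $M^k$ queries.

 Fix $x \in X$, and let $C$ be given by Lemma~\ref{lem:certificate}. In what follows, $S$ denotes the set at the start of a round. Call the round \emph{good} if $A \cap C = \emptyset$ and $|p_x(S \cup C,A) - f(x)| \leq 1/4$. Condition on all earlier rounds. The probability that $A$ meets $C$ is at most
\[
 \frac{3b^2m}{n-M} \leq \frac{M/10}{10M} = \frac{1}{100}.
\]
 Given that it does not, $A$ is a uniformly random $m$-subset of $[n] \setminus (S \cup C)$. Every permutation $\pi$ fixing $S \cup C$ pointwise has $f(x^\pi) = f(x)$. Since $f(x) \in \{0,1\}$, the difference $p_x(S \cup C,A) - f(x)$ never changes sign, and so Corollary~\ref{cor:simulation} shows that its absolute value has expectation at most $2/100$. By Markov's inequality, it exceeds $1/4$ with probability at most $8/100$. Altogether, a round fails to be good with probability at most $9/100$.

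 Consider now a good round whose vote is wrong. Then $|p_x(S,A) - f(x)| \geq 1/2$, and so $|p_x(S,A) - p_x(S \cup C,A)| \geq 1/4$. By~\eqref{eq:compressed}, these two runs differ only in the operators $O_{\tau,i}$ with $i \in C \setminus S$. Lemma~\ref{lem:hybrid} gives $w(C \setminus S) \geq 1/b$. Hence step~(c) adds a new element of $C$ to $S$ with conditional probability at least $1 - (1-1/b)^b \geq 1/2$.

 At most $|C| \leq 3b^2$ rounds can add a new element of $C$. The expected number of good rounds with a wrong vote is therefore at most $6b^2 = L/5$. It follows that the output is wrong with probability at most $9/100 + 1/5 < 1/3$.
\end{proof}

Since $q = O(k\Qq(f))$, $m = O(q^2)$ and $M = O(q^6)$, Lemmas~\ref{lem:function} and~\ref{lem:promise} prove Theorem~\ref{thm:main}. Taking $k=1$ gives Theorems~\ref{thm:function} and~\ref{thm:promise}.

\section{Discussion} \label{sec:discussion}

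\paragraph{Optimality.}
The OR function on $n$ bits has $\Rq = \Omega(n)$ and $\Qq = O(\sqrt{n})$~\cite{Grover}, so Theorem~\ref{thm:function} is tight up to the constant.

We do not know the best exponent in Theorem~\ref{thm:promise}. It is at least~$3$, since there are total functions with $\Rq(f) \geq \Qq(f)^{3-o(1)}$~\cite{BansalSinha,SSW}. In particular, symmetric promises allow strictly larger speedups than symmetric functions. For total functions one can take the exponent~$4$~\cite{ABKRT}, and it is natural to ask whether this persists for all symmetric promises.

Randomness is needed in both theorems. Distinguishing the all-zero string from the binary strings of weight $n/2$ is a symmetric problem which takes $O(1)$ randomized queries but $\Omega(n)$ deterministic ones. Also, invariance under renaming the symbols cannot take the place of invariance under permuting the positions, as Simon's problem~\cite{Simon} shows.

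\paragraph{Extensions.}
The proofs of Lemmas~\ref{lem:induction} and~\ref{lem:subsample} work for every final projection $\Pi$, and so they bound the total variation distance between entire output distributions. Theorem~\ref{thm:function} therefore holds for symmetric functions with any finite range. We end with three questions.
\begin{enumerate}
 \item For partial graph properties in the adjacency matrix model, Theorem~\ref{thm:main} gives $\Rq(f) = O(\Qq(f)^4)$. Our algorithm reads every pair inside a sample of $O(\Qq(f)^2)$ vertices. Can most of these pairs be skipped?
 \item Does Theorem~\ref{thm:function} remain true if $\Qq(f)$ is replaced by the least degree of a polynomial, in the indicators of the events $x_i = a$, which approximates $f$ on $X$ and takes values in $[0,1]$ on all of $\Sigma^n$? Our induction uses the unitarity of each step.
 \item Is there a family of permutation groups for which invariant functions have only polynomial speedups, while some functions on invariant promises have superpolynomial ones?
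\end{enumerate}

\end{document}
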